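# Polynomial Hardness of Approximation for Monotone Formulas, Label Paths and Label Cuts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Minimum Monotone Satisfying Assignment problem for formulas: given an AND/OR formula with $N$ leaves, satisfy it by setting as few variables as possible to true. The problem can be approximated within $O(\sqrt N)$. Under standard worst-case assumptions, the known hardness factors are $N^{o(1)}$. Hardness within a fixed power of $N$ was known only from the sliding-scale conjecture or from average-case conjectures.

We prove that no polynomial-time algorithm approximates the problem within $N^{1/2000}$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$. The same holds for Minimum Label $s$–$t$ Path and Minimum Label $s$–$t$ Cut, even on series-parallel graphs. More generally, for every integer $k\ge1$, a ratio of $N^{1/(2000k)}$ is impossible unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{O(\log^{1+1/k}n)})$. The proof is self-contained and does not use the PCP theorem.

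## 1 Introduction

Consider a project that is carried out by a hierarchy of firms. Some firms need all of their backers in order to operate, and others need just one. At the bottom of the hierarchy are outside investors, who take part only if they receive a guarantee. One guarantee covers all the investments of its holder, and the designer wants to launch the project with as few guarantees as possible.

This is the *Minimum Monotone Satisfying Assignment* problem (MMSA) for formulas, introduced by Goldwasser and Motwani [12] and by Alekhnovich, Buss, Moran and Pitassi [1]. It is a special case of two well-studied problems on graphs with labeled edges: connecting two terminals using few labels, and separating them by deleting few labels.

All three problems have approximation algorithms with a square-root ratio [14, 22]. The known worst-case lower bounds are larger than every polylogarithm, but their exponent tends to zero. They leave open the possibility that each problem has a polynomial-time $N^{\varepsilon}$-approximation for every $\varepsilon>0$. We rule this out, assuming that NP does not have quasi-polynomial-time algorithms.

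One step of our proof resembles the analysis of investment networks by Babaioff, Kolumbus and Winter [2]. They certify the outcome of a monotone process by an order in which each step is safe once the earlier steps are secured. In an acyclic network, a firm whose own enterprise has been secured can then be treated as an ordinary investor, and the optimal cost splits into the costs of the separate enterprises.

In Section 3 we apply a similar decomposition in the opposite direction. We turn each investor into a firm with a private network of its own, which multiplies her price by the optimum of that network. Giving every investor the same network is the usual self-improvement argument, and it does not improve the exponent of the gap. We give different investors networks of different sizes. The resulting exponent is governed by a Kraft-type inequality, which compares the gap provided by each group of variables with the number of leaves *of that group*. The total size of the starting formula enters only as an overhead, which is paid once.

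In Section 4 we construct from a 3-CNF formula a starting formula that satisfies this inequality with a constant exponent. Its variables are arranged in $O(\log\log n)$ levels. Deeper levels occupy more leaves, and we compensate by letting them work over larger fields, where they provide larger gaps. The lower bound on the cost is proved by securing the levels in order, starting from the deepest.

Section 5 combines the two parts. The reduction takes quasi-polynomial time, so we do not obtain the result from $\mathrm P\ne\mathrm{NP}$ alone. Our formulas also have unbounded depth, so the result does not extend to Label Cover.

**Discussion of the literature:** Hardness within $2^{\log^{1-\varepsilon}N}$ goes back to [1, 12]. Dinur and Safra [11] proved NP-hardness within $2^{\log^{1-o(1)}N}$, already at depth three. The PCP of Dinur, Harsha and Kindler [9] improves the factor to $N^{1/(\log\log N)^{O(1)}}$; see Hirahara [15]. These bounds carry over to label paths and label cuts [7, 22]. Polynomial integrality gaps for label cut are given by Zhang and Tang [23].

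A polynomial factor would follow from the sliding-scale conjecture [3] or the projection games conjecture [18]. Polynomial factors under dense-versus-random conjectures were obtained for circuits by Charikar, Naamad and Wirth [5], and at depth three by Chlamtáč, Makarychev and Vakilian [6]. Umans [20] obtained a polynomial factor for a different problem, in which a general circuit is only promised to accept an upward-closed set. The parameterized version of MMSA is studied by Marx [16] and by Guruswami, Lin, Ren and Zheng [13].

Several of our ingredients come from earlier work. Representing a bit by two monotone wires, and using hashing to keep them from both being true, appears in Marx [16]. Encoding an assignment by tables of polynomial values, and shrinking the degree recursively, is standard in low-error PCPs and lattice hardness [9, 10]. Our digests form a hash tree in the sense of Merkle [17], with polynomial evaluation as the hash function. The list-size estimate is a Johnson-type bound, and uniform substitution is used for labeled problems in [14].

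To our knowledge, the combination of unequal substitution with fields that grow from level to level is new, and it gives the first polynomial hardness for formula MMSA from a standard worst-case assumption.

## 2 Model

### 2.1 Formulas and Prices

A *monotone formula* is a rooted tree whose inner vertices are AND and OR gates of arbitrary fan-in, and whose leaves are labeled by variables. A variable may label many leaves. The *size* $|F|$ of a formula is its number of leaves. A set $S$ of variables *satisfies* $F$ if $F$ is true when exactly the variables of $S$ are true.

An empty OR is the constant false. Constants can be propagated away without increasing the size. A formula that is itself constant is a trivial instance, which we solve directly.

**Definition 1 (priced formula):** A *priced formula* is a monotone formula $F$ with a positive rational price $p(v)$ for each variable. We write $p(S)=\sum_{v\in S}p(v)$. We let $\mathrm{opt}(F)$ be the minimum of $p(S)$ over satisfying sets $S$, or $\infty$ if there are none.

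We also use *De Morgan formulas*. These are AND/OR formulas whose leaves are literals, that is, bits or negated bits. All logarithms are in base 2.

### 2.2 The Minimization Problems

**Definition 2 (formula MMSA):** Given a monotone formula in which every price is 1, find a satisfying set of minimum size. The size of the instance is $N=|F|$.

**Definition 3 (label path and label cut):** The input is a graph with terminals $s,t$ and one label on each edge. *Minimum Label $s$–$t$ Path* asks for a smallest set of labels whose edges contain an $s$–$t$ path. *Minimum Label $s$–$t$ Cut* asks for a smallest set of labels whose edges meet every $s$–$t$ path. The size $N$ of the instance is the number of vertices plus the number of edges.

## 3 Decomposition and Amplification

We first record how costs decompose when variables are replaced by private formulas. We then use the decomposition to turn several unequal gaps into one polynomial gap.

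### 3.1 Substitution

The following is the analogue for formulas of the acyclic decomposition in [2]. Once a private formula has been secured at its optimal cost, it behaves like a single variable of that price.

**Proposition 1 (decomposition):** *Let $\Psi$ be a monotone formula. For each of its variables $v$, let $F_v$ be a priced formula, where different $F_v$ have disjoint sets of variables. Let $F$ be obtained by replacing every occurrence of $v$ with $F_v$. Then*
$$\mathrm{opt}(F)=\min_{S\text{ satisfies }\Psi}\ \sum_{v\in S}\mathrm{opt}(F_v).$$

**Proof:** A set $A$ satisfies $F$ exactly when $S=\{v: A\text{ satisfies }F_v\}$ satisfies $\Psi$. By disjointness, such a set $A$ costs at least $\sum_{v\in S}\mathrm{opt}(F_v)$. Conversely, if $S$ satisfies $\Psi$, then the union of optimal solutions of $F_v$ over $v\in S$ satisfies $F$, by monotonicity. ∎

### 3.2 Unequal Gaps

The next definition allows each variable to provide its own gap, which we call its gain.

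**Definition 4 (graded formula):** A *graded formula* is a priced formula $\Psi$ with a *gain* $\gamma(v)\in\{2,4,8,\dots\}$ for each variable. A leaf has the gain of its variable. The formula

- is *cheap* if some satisfying set $H$ has $\sum_{v\in H}\gamma(v)p(v)\le1$;
- is *expensive* if $\mathrm{opt}(\Psi)\ge1$;
- has *exponent* $C$, for a positive integer $C$, if $\sum_{\text{leaves }\lambda}\gamma(\lambda)^{-C}\le1$.

A variable with a large gain needs only a small private formula to reach a given target gap. Such a variable can therefore afford to occur many times.

**Proposition 2 (amplification):** *Let $\Psi$ be a graded formula with exponent $C$ and gains at most $\Gamma$, where $\Gamma$ is a power of two. One can construct a priced formula $F$ with $|F|\le\Gamma^{2C}$ such that $\mathrm{opt}(F)\le1$ if $\Psi$ is cheap, and $\mathrm{opt}(F)\ge\Gamma$ if $\Psi$ is expensive. The time is polynomial in $\Gamma^C$ and the encoding length of $\Psi$.*

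**Proof:** We define a formula $F_G$ for each integer power of two $G$ with $1/\Gamma<G\le\Gamma$.

If $G\le1$, then $F_G$ is a single variable of price 1. If $G>1$, then $F_G$ is obtained from $\Psi$ by replacing each variable $v$ with a private copy of $F_{G/\gamma(v)}$, whose prices are multiplied by $\gamma(v)p(v)$. All occurrences of $v$ use the same copy. Note that $1/\Gamma<G/\gamma(v)<G$.

We prove by induction on $G$ that $|F_G|\le(\Gamma G)^C$, that $\mathrm{opt}(F_G)\le1$ if $\Psi$ is cheap, and that $\mathrm{opt}(F_G)\ge G$ if $\Psi$ is expensive. All three claims are clear for $G\le1$.

Let $G>1$. The size satisfies
$$|F_G|\le\sum_{\text{leaves }\lambda}\Big(\frac{\Gamma G}{\gamma(\lambda)}\Big)^C\le(\Gamma G)^C.$$
If $\Psi$ is cheap, Proposition 1 gives $\mathrm{opt}(F_G)\le\sum_{v\in H}\gamma(v)p(v)\le1$. If $\Psi$ is expensive, it gives
$$\mathrm{opt}(F_G)\ge\min_{S\text{ satisfies }\Psi}\ \sum_{v\in S}\gamma(v)p(v)\cdot\frac{G}{\gamma(v)}=G\cdot\mathrm{opt}(\Psi)\ge G.$$

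Take $F=F_\Gamma$. The construction builds $2\log\Gamma$ formulas, each of size at most $\Gamma^{2C}$. Each price is a product of at most $\log\Gamma$ numbers of the form $\gamma(v)p(v)$, so the time bound follows. ∎

## 4 A Single Graded Formula

In this section we reduce 3SAT to the task of distinguishing cheap from expensive graded formulas with a constant exponent.

The outline is as follows. We store an assignment in a tree of *registers*. Each register holds the table of values of a polynomial. A set of variables of low price is consistent with only a short list of polynomials in each register that matters. One hash value then selects at most one polynomial from such a list. This allows a monotone formula to read the bits of a single fixed assignment and to evaluate the 3-CNF formula on them.

Fix an integer $k\ge1$. Let $\varphi$ be a 3-CNF formula with at most $n$ variables and at most $n$ clauses, where $n\ge3$. Let $R$ be the least integer with $2^{2^R}\ge n$, so that $R\ge 1$ and $2^R<2\log n$. For $0\le j\le R$ define
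$$d_j=2^{2^{R-j}},\qquad \gamma_j=d_0^{\,4\cdot2^{\lfloor j/k\rfloor}},\qquad g_j=\gamma_j^2,\qquad q_j=\gamma_j^8,\qquad w_j=\log q_j .$$
All these numbers are powers of two, and $w_j\ge32$. We will use the relations
$$d_j=d_{j+1}^2,\qquad d_R=2,\qquad q_j\le q_{j+1}\le q_j^2,\qquad 4g_j^2d_j^2\le q_j,\qquad R+1\le d_0. \tag{1}$$

### 4.1 Messages and Registers

Let $\mathbb F_j$ be the field with $q_j$ elements, identified with $\{0,1\}^{w_j}$ through a basis over $\mathbb F_2$. It can be constructed by exhaustive search in time $q_j^{O(1)}$.

A *message of level $j$* is a vector $y=(y_0,\dots,y_{d_j-1})\in\mathbb F_j^{d_j}$. We regard it both as a string of $d_jw_j$ bits and as the polynomial $y(T)=\sum_e y_eT^e$. For $j<R$, it determines the following messages of level $j+1$.

- For $0\le i<d_{j+1}$, the *row* $\mathrm{row}_i(y)$ consists of the entries $y_{id_{j+1}},\dots,y_{(i+1)d_{j+1}-1}$, each padded with zeros to $w_{j+1}$ bits.
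- For $r\in\mathbb F_{j+1}$, the *digest* $\mathrm{dig}_r(y)$ is the message whose $i$th entry is the value at $r$ of the polynomial $\mathrm{row}_i(y)$.

Each bit position $\tau$ of $y$ is thus copied to a position $\tau'$ in one row, whose index we denote by $i(\tau)$.

**Definition 5 (registers):** The registers form a rooted tree, with the root at level 0. A register $\nu$ of level $j<R$ has a *row child* $\nu_i$ for each $0\le i<d_{j+1}$, and a *digest child* $\nu[r]$ for each $r\in\mathbb F_{j+1}$. A register $\nu$ of level $j\le R$ has a variable $X_{\nu,a,b}$ for each $(a,b)\in\mathbb F_j^2$.

The variable $X_{\nu,a,b}$ is meant to say that the message stored in $\nu$ takes the value $b$ at the point $a$. Give the registers weights
$$\theta(\text{root})=1,\qquad\theta(\nu_i)=\theta(\nu),\qquad\theta(\nu[r])=\frac{2\theta(\nu)}{q_{j+1}},$$
where $j$ is the level of $\nu$. The variables of a register $\nu$ of level $j$ have
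$$\text{price }\ \frac{\theta(\nu)}{q_jg_j}\qquad\text{and gain }\ \gamma_j. \tag{2}$$

**Definition 6 (lists):** Let $S$ be a set of variables and let $\nu$ have level $j$. Put $S_\nu=\{(a,b):X_{\nu,a,b}\in S\}$. The *list* $L_\nu$ is the set of messages $y$ of level $j$ such that $(a,y(a))\in S_\nu$ for every $a\in\mathbb F_j$. A point $r\in\mathbb F_j$ *separates* a list if the members of the list take pairwise distinct values at $r$.

The next lemma says that a sparse table has a short list, and that most points separate it. Its proof, and that of Lemma 2, are in Appendix A.

**Lemma 1 (short lists):** *If $\nu$ has level $j$ and $|S_\nu|<g_jq_j$, then fewer than $q_j/(2d_j)$ points of $\mathbb F_j$ fail to separate $L_\nu$.*

A *test of level $j$* is a De Morgan formula with at most $q_j$ leaves over the bits of a message of level $j$.

**Lemma 2 (small tests):** *For $a,b\in\mathbb F_j$, the condition $y(a)=b$ is expressed by a De Morgan formula $E_{a,b}$ with at most $q_j/4$ leaves, constructible in time $q_j^{O(1)}$. In particular, the conjunction of $E_{a,b}$ with at most $w_j$ literals is a test.*

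### 4.2 The Formula

For each register $\nu$ and each test $P$ of the same level $j$, we define a monotone formula $\Phi(\nu,P)$. Its intended meaning is that some member of $L_\nu$ passes $P$. The definition proceeds from level $R$ up to level 0.

If $j=R$, there are only $q_R^2$ messages, and we enumerate them:
$$\Phi(\nu,P)=\bigvee_{y:\,P(y)=1}\ \bigwedge_{a\in\mathbb F_R}X_{\nu,a,y(a)}. \tag{3}$$

If $j<R$, we start from the *template*
$$T_{\nu,P}=P\ \wedge\ \bigwedge_{a\in\mathbb F_j}\ \bigvee_{b\in\mathbb F_j}\big(X_{\nu,a,b}\wedge E_{a,b}\big). \tag{4}$$
Its leaves are variables of $\nu$ and literals $(\tau,\beta)$, which state that bit $\tau$ of the message equals $\beta\in\{0,1\}$. Given $S$ and a message $y$, the template is true exactly when $P(y)=1$ and $y\in L_\nu$. It is monotone when the literals are regarded as independent inputs.

We read the literals from the children of $\nu$. For $r,r',h\in\mathbb F_{j+1}$ and a literal $(\tau,\beta)$, write $i=i(\tau)$ and define
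$$\Lambda^{r,r',h}_{\tau,\beta}=\bigvee_{u\in\mathbb F_{j+1}}\Big(\Phi\big(\nu[r],\ \text{“}z(r')=h\text{ and }z_i=u\text{”}\big)\ \wedge\ \Phi\big(\nu_i,\ \text{“}z(r)=u\text{ and bit }\tau'\text{ of }z\text{ is }\beta\text{”}\big)\Big). \tag{5}$$
Both quoted conditions concern a message $z$ of level $j+1$, and both are tests by Lemma 2. Informally, $h$ selects a digest, and the $i$th entry of that digest selects a row.

Let $T^{r,r',h}_{\nu,P}$ be the template with each literal $(\tau,\beta)$ replaced by $\Lambda^{r,r',h}_{\tau,\beta}$. Set
$$\Phi(\nu,P)=\bigwedge_{r,r'\in\mathbb F_{j+1}}\ \bigvee_{h\in\mathbb F_{j+1}}T^{r,r',h}_{\nu,P}. \tag{6}$$

Finally, identify the variables of $\varphi$ with the first bits of a message of level 0. Since $\varphi$ has at most $3n\le q_0$ leaves, it is a test. Our graded formula is
$$\Psi=\Phi(\text{root},\varphi),$$
with the prices and gains in (2).

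### 4.3 Cheap and Expensive Instances

When $\varphi$ is satisfiable, it suffices to buy one table of values in each register.

**Proposition 3 (satisfiable instances):** *If $\varphi$ is satisfiable, then $\Psi$ is cheap.*

**Proof:** Store at the root a message that passes $\varphi$. If $\nu$ stores $y_\nu$, store $\mathrm{row}_i(y_\nu)$ in $\nu_i$ and $\mathrm{dig}_r(y_\nu)$ in $\nu[r]$. Let $H$ consist of the variables $X_{\nu,a,y_\nu(a)}$ for all $\nu$ and $a$.

We claim that $H$ satisfies $\Phi(\nu,P)$ whenever $P(y_\nu)=1$. At level $R$ this follows from (3). Let $\nu$ have level $j<R$, and assume the claim for its children. Given $r,r'$, choose $h=y_{\nu[r]}(r')$.

Let $(\tau,\beta)$ be a literal that is true for $y_\nu$, and let $i=i(\tau)$. Take $u=y_{\nu_i}(r)$, which is also the $i$th entry of $y_{\nu[r]}$. The messages stored in the two children pass the two tests in (5), so $\Lambda^{r,r',h}_{\tau,\beta}$ is true. The template is true on $y_\nu$, so by monotonicity $T^{r,r',h}_{\nu,P}$ is true. This proves the claim, and hence $H$ satisfies $\Psi$.

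The total weight of the registers of level $j$ is
$$\Theta_j=\prod_{i=1}^j(d_i+2)\le\Big(\prod_{i=1}^Rd_i\Big)^2\le d_0^2.$$
The set $H$ contains $q_j$ variables from each such register. Therefore
$$\sum_{v\in H}\gamma(v)p(v)\le\sum_{j=0}^R\frac{\gamma_j\Theta_j}{g_j}=\sum_{j=0}^R\frac{\Theta_j}{\gamma_j}\le\frac{(R+1)d_0^2}{d_0^4}\le1.\qquad∎$$

For the converse, fix any set $S$ of variables. Define the *load* $\ell(\nu)$ to be the total price of the variables of $S$ in $\nu$ and its descendants, divided by $\theta(\nu)$. For a register of level $j$,
$$\ell(\nu)=\frac{|S_\nu|}{q_jg_j}+\sum_i\ell(\nu_i)+\frac2{q_{j+1}}\sum_{r\in\mathbb F_{j+1}}\ell(\nu[r]), \tag{7}$$
where the two sums are absent if $j=R$.

Call $\nu$ *light* if $\ell(\nu)<1$. By (7), Lemma 1 applies to every light register. The next lemma shows that at a light register the formulas have their intended meaning.

**Lemma 3 (light registers are secured):** *If $\nu$ is light and $S$ satisfies $\Phi(\nu,P)$, then some $y\in L_\nu$ passes $P$.*

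**Proof:** At level $R$ this follows from (3). Let $\nu$ have level $j<R$, and assume the lemma for its children. Write $q=q_{j+1}$ and $d=d_{j+1}$.

*Choosing the points.* By (7), all $d$ row children are light, and fewer than $q/2$ digest children are not light. By Lemma 1, fewer than $d\cdot q/(2d)=q/2$ points fail to separate at least one of the lists $L_{\nu_i}$. Hence there is a point $r$ that separates every $L_{\nu_i}$ and for which $\nu[r]$ is light. Applying Lemma 1 to $\nu[r]$, choose a point $r'$ that separates $L_{\nu[r]}$. By (6), there is an $h$ such that $S$ satisfies $T^{r,r',h}_{\nu,P}$.

*Choosing a message.* At most one member of $L_{\nu[r]}$ takes the value $h$ at $r'$. Let $z^*$ be this member, or an arbitrary message of level $j+1$ if there is none.

For each $i$, at most one member of $L_{\nu_i}$ takes the value $z^*_i$ at $r$. Let $y^{(i)}$ be this member, or an arbitrary message of level $j+1$ if there is none.

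Define a message $y^*$ of level $j$ by letting its bit $\tau$ be bit $\tau'$ of $y^{(i(\tau))}$.

*Every true substitute is a true literal of $y^*$.* Suppose that $S$ satisfies $\Lambda^{r,r',h}_{\tau,\beta}$. Let $i=i(\tau)$, and let $u$ index a true term of (5). Both $\nu[r]$ and $\nu_i$ are light, so the induction hypothesis applies to both.

First, some $z\in L_{\nu[r]}$ has $z(r')=h$ and $z_i=u$. By uniqueness $z=z^*$, so $u=z_i^*$. Second, some member of $L_{\nu_i}$ takes the value $u$ at $r$ and has $\beta$ in position $\tau'$. By uniqueness this member is $y^{(i)}$. Thus bit $\tau$ of $y^*$ equals $\beta$.

The template is monotone in its literals, so it remains true when each substitute is replaced by the value of its literal on $y^*$. By (4), $P(y^*)=1$ and $y^*\in L_\nu$. ∎

**Proposition 4 (unsatisfiable instances):** *If $\varphi$ is unsatisfiable, then $\Psi$ is expensive.*

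**Proof:** If $p(S)<1$, then the root is light. If such an $S$ satisfied $\Psi$, Lemma 3 would give a message that passes $\varphi$. ∎

### 4.4 Counting the Leaves

The formula $\Psi$ has superpolynomial size. What matters for Proposition 2 is that the number of leaves of each level is bounded by a fixed power of the gain of that level.

**Lemma 4 (leaves per level):** *At most $\gamma_j^{256k}$ leaves of $\Psi$ are labeled by variables of level $j$.*

**Proof:** Expand the recursive definition, and refer to each occurrence of some $\Phi(\nu,P)$ as a *call* at the level of $\nu$.

A call at level $j<R$ contains $q_{j+1}^3$ copies of the template. Each copy has $q_j^2$ variable leaves and at most $q_j+q_j^3/4\le q_j^3$ literal leaves. Each literal leaf produces $2q_{j+1}$ calls at level $j+1$. By (1), the call therefore contributes at most $q_{j+1}^3q_j^2\le q_j^8$ leaves of level $j$, and it makes at most
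$$2q_{j+1}^4q_j^3\le2q_j^{11}\le q_j^{12}$$
calls at level $j+1$. A call at level $R$ has at most $q_R^3$ leaves.

Since $\sum_{i<j}2^{\lfloor i/k\rfloor}\le2k\cdot2^{\lfloor j/k\rfloor}$, we have $\prod_{i<j}q_i\le q_j^{2k}$. There are thus at most $q_j^{24k}$ calls at level $j$. The number of leaves of level $j$ is at most $q_j^{24k+8}\le q_j^{32k}=\gamma_j^{256k}$. ∎

**Theorem 1 (graded reduction):** *Fix $k\ge1$. From $\varphi$ one can compute, in time $2^{O(\log^{1+1/k}n)}$, a graded formula $\Psi$ with exponent $257k$ and gains at most $\Gamma$, where $\Gamma$ is a power of two with $256\le\Gamma\le2^{O(\log^{1+1/k}n)}$. The formula is cheap if $\varphi$ is satisfiable, and expensive otherwise.*

**Proof:** Put $\Gamma=\gamma_R\ge d_0^4\ge256$. Then
$$\log\Gamma\le4\cdot2^R\cdot2^{R/k}\le4(2\log n)^{1+1/k}.$$
By Lemma 4 and (1),
$$\sum_{\text{leaves }\lambda}\gamma(\lambda)^{-257k}\le\sum_{j=0}^R\gamma_j^{-k}\le\frac{R+1}{d_0^4}\le1.$$
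There are $\Gamma^{O(k)}$ calls, and each is written down in time $\Gamma^{O(1)}$. The last assertion is given by Propositions 3 and 4. ∎

## 5 Hardness of Approximation

We now amplify the formula of Section 4 and remove its prices. We then transfer the resulting gap to labeled graphs.

### 5.1 Monotone Formulas

**Theorem 2 (polynomial gap):** *Fix $k\ge1$. From $\varphi$ one can compute, in time $2^{O(\log^{1+1/k}n)}$, integers $\Gamma\ge256$ and $M$, and a monotone formula $F'$ with unit prices and $|F'|\le\Gamma^{1029k}$, such that:*

1. *if $\varphi$ is satisfiable, then $\mathrm{opt}(F')\le2M$;*
2. *if $\varphi$ is unsatisfiable, then $\mathrm{opt}(F')\ge\Gamma M$.*

**Proof:** Apply Proposition 2 to the formula of Theorem 1. This gives a priced formula $F$ of size at most $M=\Gamma^{514k}$. Its optimum is at most 1 in the first case and at least $\Gamma$ in the second.

Replace each variable $v$ of $F$ by the AND of
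$$a_v=\big\lceil M\cdot\min\{p(v),\Gamma\}\big\rceil$$
private variables of price 1. Call the result $F'$. Since $1\le a_v\le M\Gamma$, we have $|F'|\le M^2\Gamma\le\Gamma^{1029k}$. By Proposition 1, $\mathrm{opt}(F')$ is the minimum of $\sum_{v\in S}a_v$ over the sets $S$ that satisfy $F$.

In the first case, some satisfying set has price at most 1. It has at most $M$ variables, so its sum is at most $M+M$.

In the second case, every satisfying set has price at least $\Gamma$. It therefore has $\sum_{v\in S}\min\{p(v),\Gamma\}\ge\Gamma$, and its sum is at least $\Gamma M$. ∎

**Theorem 3 (hardness for formulas):** *For every integer $k\ge1$, formula MMSA has no polynomial-time $N^{1/(2000k)}$-approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{O(\log^{1+1/k}n)})$. Moreover, it has no quasi-polynomial-time $N^{1/2000}$-approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.*

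**Proof:** For $\Gamma\ge256$ and any $N\le5\Gamma^{1029k}$,
$$N^{1/(2000k)}\le5^{1/2000}\,\Gamma^{0.52}<\Gamma/2. \tag{8}$$
Run the approximation algorithm on $F'$. If $\varphi$ is satisfiable, it returns a solution of size less than $2M\cdot\Gamma/2=\Gamma M$. Otherwise no such solution exists.

This decides 3SAT in time $2^{O(\log^{1+1/k}n)}$ when the algorithm is polynomial, and in quasi-polynomial time when the algorithm is quasi-polynomial. Both time bounds are preserved under polynomial-time reductions. ∎

### 5.2 Labeled Networks

A formula describes a series-parallel network in two dual ways, one suited to paths and the other to cuts. This standard correspondence gives our last result.

**Theorem 4 (hardness for label paths and label cuts):** *Both statements of Theorem 3 hold for Minimum Label $s$–$t$ Path and for Minimum Label $s$–$t$ Cut, even on simple two-terminal series-parallel graphs.*

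**Proof:** Take the formula $F'$ of Theorem 2, with constants removed. Represent a leaf with variable $v$ by a path of two edges, both labeled $v$.

For the path problem, compose the children of an AND gate in series and the children of an OR gate in parallel. By induction on the formula, the edges with labels in $S$ connect the terminals exactly when $S$ satisfies $F'$.

For the cut problem, compose the children of an AND gate in parallel and the children of an OR gate in series. By induction, deleting the edges with labels in $S$ separates the terminals exactly when $S$ satisfies $F'$.

In both cases the optimum equals $\mathrm{opt}(F')$. The graph is simple and connected. It has $2|F'|$ edges, and hence at most $2|F'|+1$ vertices. Its size is at most $5\Gamma^{1029k}$, so (8) applies, and the proof of Theorem 3 goes through unchanged. ∎

Together with the algorithms of [14, 22], these theorems show that the best polynomial-time ratio for each of the three problems is $N^{\Theta(1)}$, unless NP has quasi-polynomial-time algorithms. We have not optimized the constant $1/2000$, and the correct exponent, which is at most $1/2$, remains unknown. It also remains open whether a polynomial factor follows from $\mathrm P\ne\mathrm{NP}$ alone, and whether it can be proved for formulas of constant depth.

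## Appendix A. Additional Proofs

Both lemmas are classical in substance. See [8, 19] for list-size bounds, and [4, 21] for formulas computing parity.

**Proof (Lemma 1):** Omit the subscript $j$. Two distinct messages agree at fewer than $d$ points, because their difference is a nonzero polynomial of degree less than $d$.

Suppose that $L_\nu$ contains $2g$ distinct messages. Their graphs all lie in $S_\nu$, and $2gd\le q$ by (1). Inclusion–exclusion gives
$$|S_\nu|\ge2gq-\binom{2g}{2}d\ge2gq-2g^2d\ge gq,$$
contrary to the hypothesis. Thus $|L_\nu|<2g$.

A point fails to separate $L_\nu$ only if two members agree there. The number of such points is less than $2g^2d$, which is at most $q/(2d)$ by (1). ∎

**Proof (Lemma 2):** Omit the subscript $j$. The map $y\mapsto y(a)$ is linear over $\mathbb F_2$ and surjective. Each of the $w$ bits of $y(a)$ is therefore the parity of a nonempty subset of the $dw$ bits of $y$.

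A parity of at most $2^m$ bits, and its negation, have De Morgan formulas with at most $4^m$ leaves. To see this, split the bits into two halves with parities $A$ and $B$, and recursively use
$$A\oplus B=(A\wedge\neg B)\vee(\neg A\wedge B),\qquad\neg(A\oplus B)=(A\wedge B)\vee(\neg A\wedge\neg B).$$

Since $dw$ is a power of two, the conjunction of the $w$ parity conditions has at most $w(dw)^2=w^3d^2$ leaves. For $w\ge32$ we have $w^3\le2^{w/2}=q^{1/2}$. Also $d^2\le\gamma=q^{1/8}$. Hence $E_{a,b}$ has at most $q^{5/8}\le q/4$ leaves. Adding $w$ literals keeps the size below $q$, and the construction takes time $q^{O(1)}$. ∎
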